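\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{coro}[subsection]{Corollary}

\def\C{\mathbf C}
\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\P{\mathbf P}
\def\A{\mathbf A}
\let\phi\varphi
\let\eps\varepsilon
\def\an{{\mathrm{an}}}
\def\GL{\operatorname{GL}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\val{\operatorname{val}}

\title{A non-archimedean Bloch--Ochiai theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{}
An entire curve in a complex abelian variety may be as transcendental as one wishes, yet its Zariski closure is always of a very simple kind. This was asserted by Bloch~\cite{bloch}, and established half a century later through the work of Ochiai~\cite{ochiai}, Kawamata~\cite{kawamata} and others.

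\begin{theo}[Bloch--Ochiai]
Let $\pi\colon\C^n\to A$ be the uniformization of a complex abelian variety and let $f\colon\C\to\C^n$ be a holomorphic map. Then the Zariski closure of $\pi(f(\C))$ is a translate of an abelian subvariety.
\end{theo}

This theorem has a companion of Picard type, conjectured by Lang and proved by Siu and Yeung~\cite{siu-yeung}: if $f$ is not constant, then $\pi(f(\C))$ meets every ample divisor.

When $f$ is polynomial, the Bloch--Ochiai theorem is a statement of Ax--Lindemann type. Such statements have hyperbolic counterparts, which have been central in Diophantine geometry since Pila's paper~\cite{pila}. Ullmo and Yafaev~\cite{ullmo-yafaev} showed that in the hyperbolic case too, the curve need not be algebraic.

\begin{theo}[Hyperbolic Bloch--Ochiai]
Let $\pi\colon\mathscr D\to S$ be the uniformization of a compact Shimura variety by a bounded symmetric domain $\mathscr D\subset\C^n$, and let $f\colon\C\to\C^n$ be a holomorphic map whose image meets~$\mathscr D$. Then the irreducible components of the Zariski closure of $\pi(f(\C)\cap\mathscr D)$ are weakly special.
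\end{theo}

Non-compact Shimura varieties were then treated by Giacomini~\cite{giacomini}. For ball quotients, Mok~\cite{mok} proved the Ax--Lindemann theorem without any arithmeticity assumption, and Labourie and Mozes~\cite{labourie-mozes} recently obtained a version for topological closures in which no algebraicity is required.

\subsection{}
Over a non-archimedean field, analytic curves in abelian and semi-abelian varieties are understood thanks to Cherry~\cite{cherry} and Morrow~\cite{morrow}. On the hyperbolic side, Chambert-Loir and Loeser~\cite{cll} proved an Ax--Lindemann theorem for products of Mumford curves with arithmetic Schottky groups, and Binyamini, Novikov and Saettone~\cite{bns1,bns2} have dealt with products of Drinfeld modular curves. In characteristic zero, one may also appeal to the differential Ax--Schanuel theorem of~\cite{bcfn}. These hyperbolic results concern \emph{algebraic} subvarieties of the uniformizing space. To our knowledge, the hyperbolic Bloch--Ochiai theorem had no non-archimedean counterpart.

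We prove one for all compact quotients of Drinfeld's symmetric space~$\Omega$, in every dimension and every characteristic (theorem~\ref{mt}). The statement is in fact local: it applies to any analytic germ which passes through a single point of the boundary of~$\Omega$. Moreover, the possible Zariski closures are described explicitly, as images of the Drinfeld spaces of finite extensions of the ground field. We then deduce an analogue of the theorem of Siu and Yeung, local as well and with moving divisors (theorem~\ref{picard}). This second result is only proved for quotients which have no proper geodesic subvariety; they include all those of dimension~$d$ with $d+1$ prime, in particular all surfaces. Non-compact quotients are not considered here.

The proof shows that a suitable maximal object has a large stabilizer, by translating it near a boundary point. This scheme is due to Pila~\cite{pila}, and was carried out for Schottky groups in~\cite{cll}; rescaling at a boundary point is also the basis of Mok's argument. We use neither a counting theorem nor a differential equation. Their place is taken by the remark that the rescalings of a germ form an analytic family which extends to the scale zero, so that the elements of the lattice accumulate at a point of an analytic set. Three further arguments then determine the Zariski closure. The discreteness of the valuation forces the orbits of the resulting symmetries to be lines; this implies that the Zariski closure lifts to a cone; and a cone with a unimodular stabilizer turns out to be linear.

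\section{Statement of the theorems}

\subsection{Analytic spaces}
Let $K$ be a non-archimedean local field of arbitrary characteristic, let $\varpi$ be a uniformizer of~$K$, and let $k$ be a complete algebraically closed extension of~$K$. Analytic spaces are strictly $k$-analytic spaces in the sense of~\cite{berkovich}, and smoothness is understood in the rigid analytic sense. Closed analytic subsets carry their reduced structure. Unless otherwise stated, a \emph{point} is a $k$-point.

A \emph{polydisc} is a closed polydisc with radii in~$|k^\times|$. A \emph{ball} of a polydisc~$B$ is a polydisc of the same dimension contained in~$B$.

\subsection{Drinfeld's symmetric space}
Let $M$ be a $K$-vector space of dimension $d+1\geq2$. We set
\[ E_K=\Hom_K(M,K),\qquad E=\Hom_K(M,k)=E_K\otimes_K k, \]
and we denote by~$\P$ the analytic projective space of lines in~$E$. Every non-zero $m\in M$ defines a \emph{rational hyperplane} $x(m)=0$ of~$\P$. Drinfeld's symmetric space~$\Omega$ is the complement of the union of the rational hyperplanes; it is open in~$\P$, see~\cite{drinfeld}. Its points are the classes of the \emph{injective} $K$-linear maps $x\colon M\to k$. For a non-zero vector $x\in E$ and a subset~$Y$ of~$\P$, we write $x\in Y$ if the class of~$x$ belongs to~$Y$.

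Let $G$ be the algebraic group $\GL(E_K)$. The group~$G(k)$ acts on~$E$ and on~$\P$, and its subgroup~$G(K)$ preserves~$\Omega$.

\subsection{Quotients}
Let $\Gamma$ be a torsion-free discrete cocompact subgroup of $G(K)/K^\times$, and let $\widehat\Gamma$ be its inverse image in~$G(K)$. The group~$\Gamma$ acts freely and properly on~$\Omega$. By the theorem of Mustafin~\cite{mustafin} and Kurihara~\cite{kurihara}, the quotient is the analytification of a smooth projective $k$-variety~$X$. The projection
\[ \pi\colon\Omega\to X^\an \]
is a local isomorphism, and $\Omega$ is covered by the $\Gamma$-translates of a compact subset~$\mathfrak F$. For a Zariski closed subset~$V$ of~$X$, we set $\widetilde V=\pi^{-1}(V^\an)$. By \textsc{gaga}, every $\Gamma$-invariant closed analytic subset of~$\Omega$ is of this form.

\subsection{Geodesic subvarieties}
Let $F\subset k$ be a finite extension of~$K$, and suppose that the $K$-vector space structure of~$M$ has been extended to a structure of $F$-vector space, of dimension at least~$2$. The $F$-linear maps $M\to k$ define a linear subspace~$P$ of~$\P$, and $P\cap\Omega$ is a Drinfeld symmetric space for the field~$F$. Such a subspace~$P$ will be called \emph{geodesic}. A closed subvariety~$V$ of~$X$ is \emph{geodesic} if $V^\an=\pi(P\cap\Omega)$ for some geodesic subspace~$P$.

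With this convention, a geodesic subvariety~$V$ has positive dimension, and $\dim(V)+1$ divides~$d+1$. In particular, if $d+1$ is prime, then the only geodesic subvariety of~$X$ is~$X$ itself.

We can now state our two theorems.

\begin{theo}[Non-archimedean Bloch--Ochiai theorem]\label{mt}
Let $S$ be a smooth connected analytic space and let $f\colon S\to\P$ be a morphism whose image meets both~$\Omega$ and its complement. Then the Zariski closure~$V$ of $\pi(f(S)\cap\Omega)$ in~$X$ is geodesic. More precisely, $f(S)$ is contained in a geodesic subspace~$P$ such that $V^\an=\pi(P\cap\Omega)$.
\end{theo}

The space~$S$ may be an arbitrarily small disc. The assumption that $f$ reaches the complement of~$\Omega$ cannot be omitted, since a small polydisc in any subvariety of~$X$ can be lifted to~$\Omega$.

\begin{theo}[Non-archimedean Picard theorem]\label{picard}
Assume that $X$ has no geodesic subvariety other than itself. Let $D$ be a disc and let $f\colon D\to\P$ be a morphism whose image meets both~$\Omega$ and its complement. Let $\sigma_1,\dots,\sigma_n$ be linearly independent sections of an ample line bundle on~$X$, and let $a_1,\dots,a_n$ be analytic functions on~$D$, not all zero. Then the equation
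\[ \sum_{j=1}^n a_j(t)\,\sigma_j\bigl(\pi(f(t))\bigr)=0 \]
has infinitely many isolated solutions $t\in f^{-1}(\Omega)$.
\end{theo}

Some consequences are drawn in section~\ref{sec.cons}. Section~\ref{sec.polydiscs} gathers elementary lemmas, and section~\ref{sec.rescaling} contains the rescaling argument. Theorem~\ref{mt} is proved in section~\ref{sec.proof} and theorem~\ref{picard} in the last section.

\section{Consequences and examples}\label{sec.cons}

The first corollary is the direct analogue of the theorem of Ullmo and Yafaev. It applies to entire maps $(\A^n)^\an\to\P$, and it reduces to an Ax--Lindemann statement when $f$ is algebraic.

\begin{coro}
Let $S$ be a smooth connected algebraic variety over~$k$ and let $f\colon S^\an\to\P$ be a non-constant analytic morphism whose image meets~$\Omega$. Then the Zariski closure of $\pi(f(S^\an)\cap\Omega)$ is geodesic.
\end{coro}
\begin{proof}
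By theorem~\ref{mt}, it suffices to show that the image of~$f$ is not contained in~$\Omega$. Otherwise, pulling back a suitable ratio of two elements of~$M$, we obtain a non-constant analytic function on a smooth connected affine curve which omits all values in~$K$. An invertible function on a punctured disc has a dominant monomial, so that it is meromorphic at the puncture. Our function is therefore rational, and it omits only finitely many values, a contradiction.
\end{proof}

Applied to an inclusion, theorem~\ref{mt} says that the lifts of the other subvarieties have a natural boundary.

\begin{coro}
Let $V$ be an irreducible closed subvariety of~$X$. Assume that there is a smooth connected locally closed analytic subspace~$S$ of~$\P$, not contained in~$\Omega$, such that $S\cap\Omega$ is a non-empty open subset of~$\widetilde V$. Then $V$ is geodesic. \qed
\end{coro}

Clearing denominators in a polynomial relation, we deduce from theorem~\ref{picard} a statement of algebraic independence.

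\begin{coro}
Let $X$ and~$f$ be as in theorem~\ref{picard}. The pull-backs under $\pi\circ f$ of algebraically independent rational functions on~$X$ are algebraically independent over the field of all meromorphic functions on~$D$. \qed
\end{coro}

\subsection{Examples}
When $K$ has characteristic zero, the varieties~$X$ include the connected components of certain unitary Shimura varieties, see~\cite{rapoport-zink,varshavsky}. For $K=\Q_2$ and $d=2$, they include Mumford's fake projective plane~\cite{mumford}. The second Betti number of this surface is~$1$, so that every curve on it is ample. Consequently, if an analytic arc meets both~$\Omega$ and its complement, then its image in the fake projective plane is Zariski dense and meets every curve infinitely often.

\section{Polydiscs which reach the boundary}\label{sec.polydiscs}

\subsection{}\label{ss.facts}
Besides \textsc{gaga}, we shall use the following standard facts of analytic geometry.
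\begin{enumerate}
\item[(a)] The irreducible components of an analytic space form a locally finite family. A proper closed analytic subset of an irreducible space is nowhere dense and has smaller dimension. A smooth connected space is irreducible. See~\cite{conrad}.
\item[(b)] The set of points at which the fibres of a morphism have dimension at least a given integer is a closed analytic subset of the source~\cite{ducros}.
\item[(c)] If $C$ is a closed analytic subset of a product $B\times U$ of polydiscs, then the set of $b\in B$ such that $\{b\}\times U\subset C$ is closed analytic. (Expand the equations of~$C$ in the coordinates of~$U$.)
\item[(d)] Let $T$ and~$T'$ be closed analytic subsets of a polydisc, and let $c\in T\cap T'$ be a limit of points of $T\smallsetminus T'$. Then there is a morphism from a disc to~$T$ which maps~$0$ to~$c$ and whose image is not contained in~$T'$. (Cut~$T$ down to a curve through~$c$ which is not contained in~$T'$, and normalize it.)
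\item[(e)] If $\Theta(c,u)$ is analytic near $(c_0,u_0)$, where $u$ is a single variable, and if $u_0$ is an isolated zero of $\Theta(c_0,\cdot)$, then $\Theta(c,\cdot)$ has an isolated zero close to~$u_0$ for all $c$ close to~$c_0$. (This follows from Weierstrass preparation.)
\end{enumerate}

\begin{lemm}\label{lemm.generic}
Let $B$ be a polydisc and let $Q$ be a finite dimensional $K$-subspace of~$\mathscr O(B)$. The points~$b$ such that evaluation at~$b$ is injective on~$Q$ form a dense open subset of~$B(k)$.
\end{lemm}
\begin{proof}
Since $K$ is locally compact, one has $Q\smallsetminus\{0\}=K^\times\cdot\Sigma$ for some compact set~$\Sigma$. This implies that the set in question is open. Let $B'$ be a ball of~$B$, with spectral norm~$\|\cdot\|$. There are $q_1,\dots,q_n\in\Sigma$ such that every $q\in\Sigma$ satisfies $\|q-q_i\|<\|q_i\|$ for some~$i$. The norm being multiplicative, the maximum principle applied to $q_1\cdots q_n$ gives a point $b\in B'$ such that $|q_i(b)|=\|q_i\|$ for all~$i$. No element of~$\Sigma$ vanishes at~$b$.
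\end{proof}

\begin{lemm}\label{lemm.identity}
Let $\phi\colon B\to E$ be a morphism from a polydisc and let $Y$ be a closed analytic subset of~$\Omega$. If $\phi$ maps some ball of~$B$ into~$Y$, then $\phi(b)\in Y$ for every point~$b$ such that $\phi(b)\in\Omega$.
\end{lemm}
\begin{proof}
Restricting~$\phi$ to a line which joins~$b$ to a point of the ball, we may assume that $B$ is a disc. For $m\neq0$, the function $\phi(\cdot)(m)$ is not identically zero, hence it vanishes only at $k$-points. The complement of $\phi^{-1}(\Omega)$ in the Berkovich disc thus consists of endpoints of that tree. As in \cite[lemma~5.4]{cll}, it follows that $\phi^{-1}(\Omega)$ is connected. It is then irreducible, so that it coincides with~$\phi^{-1}(Y)$.
\end{proof}

\subsection{Admissible maps}\label{ss.admissible}
Let $\phi\colon B\to E$ be a morphism from a polydisc. A point~$b$ of~$B$ is \emph{interior} if $\phi(b)\colon M\to k$ is injective. It is a \emph{boundary point} if $\phi(b)$ is neither injective nor zero; its \emph{rank} is then the rank of the $K$-linear map~$\phi(b)$. We say that $\phi$ is \emph{admissible} if it has both an interior point and a boundary point. In this case, the interior points form a dense open set, by lemma~\ref{lemm.generic}. We say that $\phi$ \emph{lies in} a closed analytic subset~$Y$ of~$\Omega$ if it maps all interior points into~$Y$; by lemma~\ref{lemm.identity}, this can be checked on any ball of interior points.

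We denote by~$\delta(\phi)$ the least dimension of a locally closed analytic subset of~$\P$ which contains the image of some ball of~$B$ on which $\phi$ does not vanish. If $\phi$ lies in~$Y$, then $\delta(\phi)\leq\dim(Y)$. The integer~$\delta(\phi)$ is unchanged if $\phi$ is composed with an element of~$G(k)$, and it does not decrease if $\phi$ is restricted to a ball.

\subsection{Gradings}\label{ss.gradings}
With a decomposition $M=\bigoplus_{j\geq0}M_j$ into $K$-subspaces, we associate the cocharacter~$\lambda$ of~$G$ given by
\[ (\lambda(a)x)(m)=a^j\,x(m),\qquad\text{for } m\in M_j. \]
This formula also makes sense for $a=0$. The next lemma is the place where the discreteness of the valuation of~$K$ is used.

\begin{lemm}\label{lemm.weights}
Assume that $M_0$ is neither~$0$ nor~$M$, and let $x\in E$ be injective. Assume that for every $a\in k$ such that $\lambda(a)x$ is not injective, the rank of $\lambda(a)x$ is at most $\dim(M_0)$. Then there is exactly one index $i>0$ such that $M_i\neq0$. Moreover, $x(M_0)$ is stable under multiplication by $x(m)/x(m')$, for all non-zero $m,m'\in M_i$.
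\end{lemm}
\begin{proof}
Set $X_j=x(M_j)\subset k$. Let $i$ be the largest index such that $M_i\neq0$. Let $\xi\in X_0$ and $\eta\in X_i$ be non-zero, and let $a\in k$ satisfy $a^i=\xi/\eta$. Then $\lambda(a)x$ is not injective. Its image $\sum_j a^jX_j$ contains~$X_0$, which has dimension $\dim(M_0)$. The hypothesis thus implies
\begin{equation}\label{eq.incl}
a^jX_j\subset X_0\qquad\text{for all } j.
\end{equation}
For $j=i$, this is the second assertion.

Suppose that $X_j$ contains a non-zero element~$\zeta$ for some $j$ with $0<j<i$, and set $\theta=j/i$. Normalize the valuation of~$k$ by $\val(K^\times)=\Z$. Elements whose valuations are distinct modulo~$\Z$ are linearly independent over~$K$; consequently, the set $\val(X_0\smallsetminus\{0\})$ is a finite union of classes modulo~$\Z$. By~\eqref{eq.incl}, this set is stable under the map
\[ \nu\mapsto\theta\nu+\val(\zeta)-\theta\val(\eta). \]
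Hence it contains a translate of~$\theta^n\Z$ for every~$n$. The number of classes modulo~$\Z$ met by such a translate is the denominator of~$\theta^n$, which tends to infinity. This is a contradiction.
\end{proof}

\section{Rescaling at a boundary point}\label{sec.rescaling}

\subsection{}\label{ss.rescaling}
Let $\phi$ be an admissible map, given with a boundary point of rank~$r$. We take affine coordinates $(t,w)$ centred at this point, where $t$ is a single variable, in such a way that the axis $w=0$ contains an interior point. For every non-zero $m\in M$, the function $t\mapsto\phi(t,0)(m)$ has a finite order of vanishing at~$0$. Splitting the corresponding filtration of~$M$, we obtain a decomposition $M=\bigoplus_{j\geq0}M_j$ and a vector $x_0\in E$, injective on each~$M_j$, such that
\[ \phi(t,0)(m)=x_0(m)\,t^j+\mathrm O(t^{j+1}),\qquad\text{for } m\in M_j. \]
One has $\dim(M_0)=r$, so that $M_0$ is neither~$0$ nor~$M$. Let $\lambda$ be the cocharacter of this decomposition, and let $n$ be an integer larger than all~$j$ such that $M_j\neq0$. Expanding in power series, one sees that the map
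\begin{equation}\label{eq.rescaled}
\widetilde\phi(\eps,u,w)=\lambda(\eps)^{-1}\phi(\eps u,\eps^nw)
\end{equation}
extends analytically to $\eps=0$, and that
\begin{equation}\label{eq.limit}
\widetilde\phi(0,u,w)=\lambda(u)x_0.
\end{equation}
Here $(u,w)$ may range over any given polydisc, provided that $|\eps|$ is small enough. The map $m\mapsto(\lambda(u)x_0)(m)$ from~$M$ to~$k[u]$ is injective. By lemma~\ref{lemm.generic}, the map $u\mapsto\lambda(u)x_0$ is therefore admissible on every disc centred at~$0$, the origin being a boundary point of rank~$r$.

Since $\Gamma$ is cocompact, there are a sequence $(\eps_i)$ of powers of~$\varpi$ tending to~$0$ and elements $\gamma_i\in\widehat\Gamma$ such that the sequence
\[ h_i=\gamma_i\lambda(\eps_i) \]
converges to an element~$h$ of~$G(K)$. By construction,
\begin{equation}\label{eq.gamma}
h_i\,\widetilde\phi(\eps_i,u,w)=\gamma_i\,\phi(\eps_iu,\eps_i^nw).
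\end{equation}

\begin{prop}\label{prop.lines}
Let $Z\subset V$ be Zariski closed subsets of~$X$, where $Z$ may be empty. Let $\mathscr S$ be the set of admissible maps which lie in~$\widetilde V$ and do not lie in~$\widetilde Z$. Assume that $\mathscr S$ is not empty, and let $\delta$ be the maximum of $\delta(\phi)$ for $\phi\in\mathscr S$.

There exist a map $\Phi\in\mathscr S$ with $\delta(\Phi)=\delta$, a decomposition $M=M'\oplus M''$ into non-zero $K$-subspaces, a finite extension $F\subset k$ of~$K$, a structure of $F$-vector space on~$M'$ extending its $K$-structure, and elements $v\in E$ and $m_1\in M''$, with the following properties:
\begin{enumerate}
\item The map~$v$ vanishes on~$M'$, is injective on~$M''$, takes its values in~$F$, and $v(m_1)=1$;
\item Every value~$x$ of~$\Phi$ is $F$-linear on~$M'$ and agrees with $x(m_1)v$ on~$M''$;
\item If $x$ is a value of~$\Phi$ which belongs to~$\Omega$, then every point of~$\Omega$ on the line through~$x$ and~$v$ belongs to~$\widetilde V$.
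\end{enumerate}
\end{prop}
\begin{proof}
Among the maps $\phi\in\mathscr S$ with $\delta(\phi)=\delta$, let us choose one which has a boundary point of the largest possible rank~$r$. We apply the construction of~\S\ref{ss.rescaling} to this point.

\emph{Step 1: an arc of translates.}
Choose $u_0$ such that $|u_0|\leq1$ and $\lambda(u_0)x_0\in\Omega$. Since $h$ preserves~$\Omega$, there are a polydisc $H\subset G_k^\an$ centred at~$h$, a disc~$D$ centred at~$0$, and a ball~$U$ centred at $(u_0,0)$ of the unit polydisc~$B_1$, such that $\widetilde\phi$ is defined on $D\times B_1$ and such that the map $(g,\eps,u,w)\mapsto g\,\widetilde\phi(\eps,u,w)$ sends $H\times D\times U$ into~$\Omega$. By~\ref{ss.facts}\,(c), the set
\[ T_V=\{(g,\eps)\in H\times D\,;\ g\,\widetilde\phi(\eps,U)\subset\widetilde V\} \]
is closed analytic, and so is the set~$T_Z$ defined in the same way. By~\eqref{eq.gamma} and lemma~\ref{lemm.identity}, the point $(h_i,\eps_i)$ belongs to $T_V\smallsetminus T_Z$ for all large~$i$. These points converge to $(h,0)$, and $\eps_i\neq0$. By~\ref{ss.facts}\,(d), there is a morphism
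\[ s\mapsto(h(s),\eps(s)) \]
from a disc~$D'$ to~$T_V$, with $h(0)=h$ and $\eps(0)=0$, whose image is not contained in $T_Z\cup\{\eps=0\}$. Shrinking~$D'$, we may assume that $\eps(s)$ is the product of~$s^c$ by an invertible function, for some integer $c\geq1$.

On the polydisc $B=D'\times B_1$, set
\[ \Phi(s,u,w)=h(s)\,\widetilde\phi(\eps(s),u,w). \]
By~\eqref{eq.limit}, the origin is a boundary point of~$\Phi$. The ball $D'\times U$ is mapped into~$\widetilde V$, but not into~$\widetilde Z$. Thus $\Phi\in\mathscr S$. For $s\neq0$, one has
\begin{equation}\label{eq.slice}
\Phi(s,u,w)=g(s)\,\phi(\eps(s)u,\eps(s)^nw),\qquad\text{where } g(s)=h(s)\lambda(\eps(s))^{-1}.
\end{equation}
The image under~$\Phi$ of any ball therefore contains a translate of the image of a ball under~$\phi$. Hence $\delta(\Phi)\geq\delta(\phi)$, so that $\delta(\Phi)=\delta$.

\emph{Step 2: a one-parameter group of symmetries.}
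Let $N$ be a locally closed analytic subset of~$\P$, of dimension~$\delta$, which contains the image under~$\Phi$ of a ball. By minimality of its dimension, its singular locus does not contain this image. We can thus find in that ball an interior point $b_1=(s_1,u_1,w_1)$, with $s_1\neq0$, whose image is a smooth point of~$N$. After shrinking, we may assume that $N$ is isomorphic to a polydisc, that it is closed in a polydisc $\Delta\subset\Omega$ of an affine chart of~$\P$, and that it contains the image of a ball~$B'$ centred at~$b_1$. The closed subset $N\cap\widetilde V$ contains~$\Phi(B')$, hence has dimension at least~$\delta$. Therefore $N\subset\widetilde V$.

By~\eqref{eq.slice}, there is a ball~$U'$ in the domain of~$\phi$ such that $g(s)\phi(U')\subset N$ for all $s$ close to~$s_1$. Let $s$ and~$s'$ be close to~$s_1$, and set $q=g(s')g(s)^{-1}$. Being close to the identity, $q$ preserves~$\Delta$. The closed analytic subset $N\cap q^{-1}N$ of~$N$ contains $g(s)\phi(U')$, so that its dimension is at least $\delta(\phi)=\dim(N)$. It follows that
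\begin{equation}\label{eq.stab}
qN\subset N.
\end{equation}

Fix $\rho\in|k^\times|$ with $\rho<1$. For $s\in D'$ and $|\tau|\leq\rho$, set
\[ q(s,\tau)=h(s+s\tau)\,\lambda\!\left(\frac{\eps(s)}{\eps(s+s\tau)}\right)h(s)^{-1}. \]
If $s\neq0$, this is $g(s+s\tau)g(s)^{-1}$. The important point is that $q(s,\tau)$ is analytic at $s=0$ as well, with
\[ q(0,\tau)=\mu\bigl((1+\tau)^{-c}\bigr),\qquad\text{where } \mu(a)=h\lambda(a)h^{-1}. \]
By~\eqref{eq.stab}, the morphism $(s,\tau,b)\mapsto q(s,\tau)\Phi(b)$ maps a ball centred at $(s_1,0,b_1)$ into~$\widetilde V$. By lemma~\ref{lemm.identity}, all its values which belong to~$\Omega$ belong to~$\widetilde V$. Let us take $s=0$. The function $(1+\tau)^{-c}$ maps every neighbourhood of~$0$ onto a neighbourhood of~$1$, so that $\mu(a)\Phi(b)\in\widetilde V$ for all $(a,b)$ close to $(1,b_1)$. By lemma~\ref{lemm.identity} again, the map
\[ \Psi(a,b)=\mu(a)\Phi(b) \]
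lies in~$\widetilde V$, where $b\in B$ and $a$ ranges over a disc of arbitrarily large radius. Its restriction to $a=1$ is~$\Phi$, whence $\Psi\in\mathscr S$. As in step~1, one has $\delta(\Psi)\geq\delta(\Phi)$, so that $\delta(\Psi)=\delta$. By the choice of~$r$, \emph{every boundary point of~$\Psi$ has rank at most~$r$}.

\emph{Step 3: the orbits are lines.}
Since $h\in G(K)$, the cocharacter~$\mu$ is associated with a decomposition of~$M$ whose summand~$M'$ of degree~$0$ has dimension~$r$. By step~2, lemma~\ref{lemm.weights} applies to this decomposition and to $x=\Phi(b)$, for every interior point~$b$. In particular, there is a single other non-zero summand; we call it~$M''$.

For $m\in M$, let $\Phi_m\in\mathscr O(B)$ be the function $b\mapsto\Phi(b)(m)$. By lemma~\ref{lemm.generic}, we may choose the interior point~$b$ so that evaluation at~$b$ is injective on the $K$-span of the products $\Phi_m\Phi_{m'}$. Fix a non-zero element~$m_1$ of~$M''$. For $m\in M''$ and $m'\in M'$, lemma~\ref{lemm.weights} provides $m^*\in M'$ such that the function $\Phi_m\Phi_{m'}-\Phi_{m_1}\Phi_{m^*}$ vanishes at~$b$; this function is then identically zero. In other words, the fractions $\Phi_m/\Phi_{m_1}$, for $m\in M''$, preserve the non-zero finite dimensional $K$-vector space $\{\Phi_{m'}\,;\ m'\in M'\}$.

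These fractions therefore generate a finite extension~$F$ of~$K$ inside the field of fractions of~$\mathscr O(B)$. As $k$ is algebraically closed, one has $F\subset k$. The formula $\Phi_{\alpha m'}=\alpha\Phi_{m'}$ makes $M'$ an $F$-vector space. Define~$v$ to be zero on~$M'$ and $m\mapsto\Phi_m/\Phi_{m_1}$ on~$M''$. Properties (1) and~(2) are then clear.

Finally, let $x\in\Omega$ be a value of~$\Phi$. The vectors $\mu(a)x$, for $a\in k$, represent all the points of the line through~$x$ and~$v$ except~$v$, which does not belong to~$\Omega$. Since $\Psi$ lies in~$\widetilde V$, property~(3) holds.
\end{proof}

\section{Proof of theorem~\ref{mt}}\label{sec.proof}

The theorem will follow from its special case for polydiscs.

\begin{prop}\label{mt-bis}
Let $\phi\colon B\to E$ be an admissible map, and let $V$ be the Zariski closure in~$X$ of the image of its interior points. There exists a geodesic subspace~$P$ such that the irreducible components of~$\widetilde V$ are the $\Gamma$-translates of $P\cap\Omega$.
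\end{prop}

\begin{lemm}
Theorem~\ref{mt} follows from proposition~\ref{mt-bis}.
\end{lemm}
\begin{proof}
The inverse image under~$f$ of some rational hyperplane is a non-empty closed analytic subset of~$S$, hence it contains a $k$-point. This point has a neighbourhood~$B$ which is a polydisc and on which $f$ lifts to a nowhere vanishing morphism $\phi\colon B\to E$. Since $S$ is irreducible and $f(S)$ meets~$\Omega$, no rational hyperplane contains~$f(B)$. By lemma~\ref{lemm.generic}, $\phi$ is admissible.

Let $V$ and~$P$ be as in proposition~\ref{mt-bis}. A ball of interior points of~$B$ is mapped into one irreducible component of~$\widetilde V$, which we may assume to be $P\cap\Omega$. Then $f^{-1}(P)$ contains a ball, so that $f(S)\subset P$. Hence $\pi(f(S)\cap\Omega)$ is contained in $\pi(P\cap\Omega)=V^\an$, and its Zariski closure is~$V$.
\end{proof}

\subsection{}\label{ss.ruled}
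From now on, $\phi$ and~$V$ are as in proposition~\ref{mt-bis}. A ball of interior points is mapped into one irreducible component of~$V$; by lemma~\ref{lemm.identity}, it follows that $V$ is irreducible.

We shall apply proposition~\ref{prop.lines} twice. The first application shows that $\widetilde V$ is covered by lines (lemma~\ref{lemm.ruled}). Following these lines to the boundary produces an admissible map of dimension $\dim(V)$ (lemma~\ref{lemm.full}). The second application then shows that a component of~$\widetilde V$ is a cone (lemma~\ref{lemm.cone}), and we conclude by computing a Haar measure.

The pairs $(x,\ell)$, where $x\in\Omega$ and $\ell$ is a line of~$\P$ through~$x$, form the projectivized tangent bundle of~$\Omega$. For a closed analytic subset~$Y$ of~$\Omega$, let $R(Y)$ be the set of pairs such that the germ of~$\ell$ at~$x$ is contained in~$Y$. It is a closed analytic subset, defined by the vanishing of all Taylor coefficients along~$\ell$ of local equations of~$Y$. The set $R(\widetilde V)$ is $\Gamma$-invariant. By \textsc{gaga}, it is the inverse image of a Zariski closed subset~$R$ of the projectivized tangent bundle of~$X$.

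\begin{lemm}\label{lemm.ruled}
The projection $R\to V$ is surjective.
\end{lemm}
\begin{proof}
Its image~$Z$ is Zariski closed. If $Z\neq V$, then $\phi$ lies in~$\widetilde V$ and does not lie in~$\widetilde Z$. Proposition~\ref{prop.lines} furnishes an admissible map~$\Phi$ which does not lie in~$\widetilde Z$. But property~(3) of that proposition implies that it does.
\end{proof}

\begin{lemm}\label{lemm.full}
There exists an admissible map~$\psi$ which lies in~$\widetilde V$ and satisfies $\delta(\psi)=\dim(V)$.
\end{lemm}
\begin{proof}
Let us choose an irreducible component of~$R$ which dominates~$V$, say of dimension~$n$, and a smooth point of this component at which the fibre over~$V$ has dimension $n-\dim(V)$. A small neighbourhood of this point is a polydisc~$B'$ centred at~$0$, which we lift to~$R(\widetilde V)$. Shrinking~$B'$, we find morphisms $x,\xi\colon B'\to E$, everywhere linearly independent, such that the pair attached to $b\in B'$ consists of the point~$x(b)$ and of the line through $x(b)$ and~$\xi(b)$. Set
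\[ \psi(b,t)=x(b)+t\,\xi(b), \]
where $t$ ranges over a disc centred at~$0$. Choose $m\in M$ such that $\xi(0)(m)\neq0$. If the disc is large enough, then $\psi(0,t)(m)$ vanishes for some~$t$, so that $\psi$ is admissible. By lemma~\ref{lemm.identity}, applied to each line, $\psi$ lies in~$\widetilde V$.

Consider $\psi$ as a morphism to~$\P$. Its fibre through $(0,0)$ meets the hypersurface $t=0$ in dimension $n-\dim(V)$, hence it has dimension at most $n+1-\dim(V)$ at that point. On the other hand, the fibres have dimension at least $n+1-\delta(\psi)$ at all points of some ball, hence everywhere, by~\ref{ss.facts}\,(b). Thus $\delta(\psi)\geq\dim(V)$, and the opposite inequality always holds.
\end{proof}

\subsection{}\label{ss.cone}
We apply proposition~\ref{prop.lines} with $Z=\emptyset$, and we keep its notation $\Phi$, $M'$, $M''$, $F$, $v$,~$m_1$. By lemma~\ref{lemm.full}, one has $\delta(\Phi)=\dim(V)$. By lemma~\ref{lemm.identity}, $\Phi$ lies in an irreducible component~$Y$ of~$\widetilde V$. Since $\dim(Y)=\dim(V)$, it lies in no proper closed analytic subset of~$Y$.

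Let $W\subset E$ be the $k$-linear span of the vectors $x\in Y$. By what precedes, $W$ is also spanned by the values of~$\Phi$. Consequently,
\begin{equation}\label{eq.W}
\text{every $x\in W$ is $F$-linear on $M'$ and agrees with $x(m_1)v$ on $M''$.}
\end{equation}

Let $A$ be the set of vectors $a\in E$ such that $x+ta\in Y$ whenever $x\in Y$, $t\in k$ and $x+ta\in\Omega$. By lemma~\ref{lemm.identity}, for each~$x$ it suffices to check this condition for small~$t$. It follows that $A$ is a $k$-linear subspace of~$W$.

\begin{lemm}\label{lemm.cone}
The vector~$v$ belongs to~$A$.
\end{lemm}
\begin{proof}
For $x\in\Omega$, let $\ell_x$ be the line through~$x$ and~$v$; it is well defined because $v\notin\Omega$. The set~$Y_1$ of points~$x$ such that $(x,\ell_x)\in R(Y)$ is a closed analytic subset of~$Y$. Let $Y_2$ be the intersection of~$Y$ with the union of the other components of~$\widetilde V$. By property~(3) of proposition~\ref{prop.lines}, $\Phi$ lies in $Y_1\cup Y_2$. Hence $Y=Y_1\cup Y_2$, and $Y=Y_1$ since $Y$ is irreducible.
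\end{proof}

Let us now consider the $K$-vector space
\[ I=\{T\in\End_K(E_K)\,;\ T(W)\subset A\}. \]
It is stable under multiplication, since $A\subset W$. Let $e\in\End_K(E_K)$ be the idempotent which sends~$x$ to the map equal to~$0$ on~$M'$ and to~$x$ on~$M''$. By~\eqref{eq.W}, one has $ex=x(m_1)v$ for $x\in W$. Thus $e\in I$, by lemma~\ref{lemm.cone}.

\begin{lemm}\label{lemm.unimodular}
The $K$-vector spaces $eI$ and~$Ie$ have the same dimension.
\end{lemm}
\begin{proof}
Let $L$ be the stabilizer of~$Y$ in~$G(K)$; it is a closed subgroup containing~$K^\times$. We first show that $\widehat\Gamma\cap L$ is cocompact in~$L$. Write $G(K)=\widehat\Gamma\cdot C$, with $C$ compact, and fix a point $x\in Y$. If $g=\gamma c$ belongs to~$L$, where $\gamma\in\widehat\Gamma$ and $c\in C$, then $\gamma^{-1}Y=cY$ is a component of~$\widetilde V$ which meets the compact set~$Cx$. There are finitely many such components. Thus $\gamma$ belongs to one of finitely many cosets $(\widehat\Gamma\cap L)\gamma_j$, which proves our assertion.

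The group $L/K^\times$ therefore has a discrete cocompact subgroup. It is thus unimodular, and so is its central extension~$L$.

Let $L_0=G(K)\cap(1+I)$. This is the group of elements of~$G(K)$ which preserve $W$ and~$A$ and act trivially on~$W/A$. If $g\in L_0$ and $x\in Y$, then $gx$ belongs to $x+A$ and to~$\Omega$, hence to~$Y$. So $L_0$ is a closed subgroup of~$L$. It is normal, because $L$ preserves $W$ and~$A$. Consequently, $L_0$ is unimodular.

Now $L_0$ is open in the affine space $1+I$, on which left and right translations act by affine maps. Its left and right Haar measures are the quotients of the additive Haar measure by the moduli of the endomorphisms $T\mapsto gT$ and $T\mapsto Tg$ of~$I$, respectively. These two moduli must then be equal, for every $g\in L_0$. For $g=1+(\varpi-1)e$, the two determinants are $\varpi^{\dim(eI)}$ and $\varpi^{\dim(Ie)}$. The lemma follows.
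\end{proof}

\begin{prop}\label{prop.linear}
One has $A=W$. Moreover, the $F$-structure of~$M'$ extends to~$M$ in such a way that $W=\Hom_F(M,k)$.
\end{prop}
\begin{proof}
An endomorphism $T\in\End_K(E_K)$ acts on~$E$ by $x\mapsto x\circ{}^{\mathrm t}T$, where ${}^{\mathrm t}T\in\End_K(M)$. Since $W$ contains an injective map, $T$ is determined by its restriction to~$W$.

The elements of~$eI$ act on~$W$ as $x\mapsto\beta(x)v$, where $\beta$ is a $k$-linear form on~$W$; let $\mathscr M$ be the $K$-vector space of the forms so obtained. The element~$Te$ of~$Ie$ acts on~$W$ as $x\mapsto x(m_1)Tv$; let $\mathscr A=\{Tv\,;\ T\in I\}\subset A$. By lemma~\ref{lemm.unimodular},
\begin{equation}\label{eq.dim}
\dim_K(\mathscr M)=\dim_K(\mathscr A).
\end{equation}

For $m\in M$, let $\beta_m$ be the form $x\mapsto x(m)$ on~$W$. The form $\beta_{m_1}$ belongs to~$\mathscr M$, since it corresponds to~$e$. Let $m\in M'$, and let $T$ be the transpose of the $K$-linear endomorphism $m'\mapsto v(m')m$ of~$M$. By~\eqref{eq.W}, one has $Tx=x(m)v$ for $x\in W$, so that $T=eT\in eI$ and $\beta_m\in\mathscr M$. Since $\beta_m=v(m)\beta_{m_1}$ for $m\in M''$, we see that \emph{$\mathscr M$ spans the dual of~$W$ over~$k$}.

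Set $F'=\{\beta(v)\,;\ \beta\in\mathscr M\}$. It is a finite dimensional $K$-subspace of~$k$ which contains~$1$. For $\beta\in\mathscr M$ and $T\in I$, one has $\beta\circ T\in\mathscr M$, and in particular $\beta(Tv)\in F'$. Taking for~$T$ the element $x\mapsto\beta'(x)v$ of~$eI$, we get $\beta(v)\beta'\in\mathscr M$. Thus $F'\mathscr M\subset\mathscr M$, so that $F'$ is a subring of~$k$, hence a field. With the same~$T$ and any $T'\in I$, the relation $T'Tv=\beta'(v)T'v$ shows that $F'\mathscr A\subset\mathscr A$.

Evaluation therefore defines an $F'$-linear map $\mathscr A\to\Hom_{F'}(\mathscr M,F')$. It is injective because $\mathscr M$ spans the dual of~$W$, and it is then bijective by~\eqref{eq.dim}. Let $(\beta_1,\dots,\beta_n)$ and $(a_1,\dots,a_n)$ be dual bases of~$\mathscr M$ and~$\mathscr A$ over~$F'$. The relations $\beta_i(a_j)=\delta_{ij}$ show that both families are linearly independent over~$k$. Consequently,
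\[ \dim_k(W)=n\leq\dim_k(A), \]
and $A=W$.

Let $\alpha\in F$ and let $m\in M'$ be non-zero. The forms $\beta_m\neq0$ and $\alpha\beta_m=\beta_{\alpha m}$ both belong to~$\mathscr M$; comparing their coordinates in the basis~$(\beta_i)$, we find that $\alpha\in F'$. Conversely, if $\alpha\in F'$, then $\alpha v=Tv$ for some $T\in eI$, so that $\alpha=v({}^{\mathrm t}Tm_1)$. We have proved that
\[ F\subset F'\subset v(M'')\subset F. \]
Thus $v$ identifies $M''$ with~$F$. This makes $M=M'\oplus M''$ an $F$-vector space, and \eqref{eq.W} shows that $W\subset\Hom_F(M,k)$. Finally, $m\mapsto\beta_m$ is an injective $F$-linear map from~$M$ to~$\mathscr M$. Hence $\dim_F(M)\leq n=\dim_k(W)$, and $W=\Hom_F(M,k)$.
\end{proof}

\subsection{}
Let $P$ be the geodesic subspace defined by~$W$. The equality $A=W$ means that $Y=P\cap\Omega$. The union of the $\Gamma$-translates of~$Y$ is a union of irreducible components of~$\widetilde V$, hence a $\Gamma$-invariant closed analytic subset of~$\Omega$. It is thus the inverse image of a closed subset of~$V$ of dimension $\dim(V)$. Since $V$ is irreducible, this union is~$\widetilde V$. Proposition~\ref{mt-bis} is proved, and with it theorem~\ref{mt}.

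\section{A Picard theorem}

\subsection{}
In this section, we assume that $X$ has no geodesic subvariety other than itself. To solve an equation, we let its $\Gamma$-translates converge to a simpler one and use the persistence of isolated zeros. In the complex setting, this is a usual approach to equations in automorphic functions; see for example~\cite{eterovic-zhao,aslanyan}.

Let $\sigma$ be a non-zero section of an ample line bundle on~$X$, and let $\psi$ be an admissible map defined on a disc. By theorem~\ref{mt} and lemma~\ref{lemm.identity}, $\sigma\circ\pi\circ\psi$ does not vanish on any ball. Hence \emph{all its zeros are isolated}.

We recall the proof of the following well-known version of Liouville's theorem.

\begin{lemm}\label{lemm.liouville}
Let $\ell$ be a line of~$\P$ which meets~$\Omega$. Every bounded analytic function on $\ell\cap\Omega$ is constant.
\end{lemm}
\begin{proof}
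The set $\Lambda=\ell\smallsetminus\Omega$ is compact and consists of $k$-points. Choose a coordinate on~$\ell$ such that $\infty\notin\Lambda$. Let $g$ be an analytic function on $\ell\cap\Omega$ with $|g|\leq1$, and let $z\in k$ be a point at distance $\rho_0>0$ from~$\Lambda$. For $\rho\in|k^\times|$ with $\rho<\rho_0$, cover~$\Lambda$ by finitely many disjoint open discs of radius~$\rho$ centred on~$\Lambda$. On their complement, the Mittag-Leffler decomposition \cite[\S2.2]{fvdp} gives $g=g(\infty)+\sum g_j$, where $g_j$ is analytic outside the $j$th disc, vanishes at infinity, and is bounded by~$1$. Then $|g_j(z)|\leq\rho/\rho_0$ for every~$j$, whence $|g(z)-g(\infty)|\leq\rho/\rho_0$. It remains to let $\rho$ tend to~$0$.
\end{proof}

\begin{prop}\label{prop.polynomial}
Let $\psi\colon\A^1\to E$ be a polynomial map which has an interior point and a boundary point. Then $\sigma\circ\pi\circ\psi$ vanishes at some interior point.
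\end{prop}
\begin{proof}
Suppose that there are counterexamples, the section~$\sigma$ being fixed. Choose one, say~$\psi$, with a boundary point of the largest possible rank~$r$, and apply the construction of~\S\ref{ss.rescaling} to this point. Let $\psi_\infty(u)=h\lambda(u)x_0$. If $\sigma\circ\pi\circ\psi_\infty$ had a zero, this zero would be isolated, and \ref{ss.facts}\,(e) together with~\eqref{eq.gamma} would give a zero of $\sigma\circ\pi\circ\psi$. Thus $\psi_\infty$ is a counterexample as well, and its boundary points have rank at most $r=\dim(M_0)$.

We may then apply lemma~\ref{lemm.weights} to any injective vector $x=\lambda(u_0)x_0$. It shows that the image of~$\psi_\infty$ in~$\P$ is a line~$\ell$ deprived of one point, which does not belong to~$\Omega$. So $\sigma\circ\pi$ has no zero on $\ell\cap\Omega$.

The open subset $X_\sigma$ of~$X$ where $\sigma$ does not vanish is affine, and $\pi$ is not constant on $\ell\cap\Omega$. By lemma~\ref{lemm.liouville}, there are a regular function~$g$ on~$X_\sigma$ and points $y_i\in\ell\cap\Omega$ such that $|g(\pi(y_i))|\to\infty$. Choose $\gamma'_i\in\Gamma$ such that $\gamma'_iy_i\in\mathfrak F$.

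The Plücker vector of~$\ell$ belongs to $(\bigwedge^2E_K)\otimes_KQ$, for some finite dimensional $K$-subspace~$Q$ of~$k$. This space is stable under~$G(K)$ and is finite dimensional over~$K$. Passing to a subsequence, we may therefore assume that the lines $\gamma'_i\ell$ converge to a line~$\ell'$ defined over~$k$. Let $y$ be a cluster point of the sequence $(\gamma'_iy_i)$ in the compact subset~$\mathfrak F$ of the Berkovich space~$\Omega$. Then $y$ belongs to~$\ell'$. Moreover, $\sigma\circ\pi$ vanishes at~$y$, for otherwise $g\circ\pi$ would be bounded near~$y$.

The line~$\ell'$ meets both~$\Omega$ and its complement. The zeros of $\sigma\circ\pi$ on $\ell'\cap\Omega$ are thus isolated $k$-points, and $y$ is one of them. By~\ref{ss.facts}\,(e), $\sigma\circ\pi$ has a zero on $\gamma'_i\ell\cap\Omega$ for large~$i$, hence on $\ell\cap\Omega$. This contradiction proves the proposition.
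\end{proof}

\subsection{Proof of theorem~\ref{picard}}
Let us choose the coordinate~$t$ so that $f(0)\notin\Omega$. On a smaller disc centred at~$0$, the morphism~$f$ lifts to an admissible map~$\phi$ for which $0$ is a boundary point. Dividing the functions~$a_j$ by a common power of~$t$, we may assume that the section $\sigma=\sum_j a_j(0)\sigma_j$ is not zero.

Apply the construction of~\S\ref{ss.rescaling} to~$\phi$ at the origin. By proposition~\ref{prop.polynomial}, there is a point~$u_0$ such that $h\lambda(u_0)x_0\in\Omega$ and which is an isolated zero of $u\mapsto\sigma(\pi(h\lambda(u)x_0))$. Necessarily, $u_0\neq0$. After trivializing the line bundle near $\pi(h\lambda(u_0)x_0)$, the expression
\[ \Theta(g,\eps,u)=\sum_{j=1}^n a_j(\eps u)\,\sigma_j\bigl(\pi(g\,\widetilde\phi(\eps,u))\bigr) \]
is an analytic function near $(h,0,u_0)$, and $u_0$ is an isolated zero of $\Theta(h,0,\cdot)$. By~\ref{ss.facts}\,(e), for large~$i$ the function $\Theta(h_i,\eps_i,\cdot)$ has an isolated zero~$u_i$, and $u_i\to u_0$. By~\eqref{eq.gamma}, one has
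\[ \Theta(h_i,\eps_i,u)=\sum_{j=1}^n a_j(\eps_iu)\,\sigma_j\bigl(\pi(f(\eps_iu))\bigr). \]
The points $t_i=\eps_iu_i$ are therefore isolated solutions of the equation of theorem~\ref{picard}. They are non-zero and tend to~$0$, so that there are infinitely many of them. \qed

\end{document}
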